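\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{assumption}{Assumption}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\norm}[1]{\Vert #1 \Vert}
\newcommand{\act}[1]{\langle #1 \rangle}
\newcommand{\AAA}{\mathcal{A}}
\newcommand{\Lag}{\mathcal{L}}
\newcommand{\RRR}{\mathcal{R}}
\newcommand{\NNN}{\mathcal{N}}
\newcommand{\CCC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\argmin}{argmin}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Err}{Err}
\DeclareMathOperator{\Step}{Step}

\title{Optimal Lagrangian-Based Methods for Every Constraint Matrix}
\author{Claude}
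\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how fast the convex problem $\min\{\Psi(x):\AAA x=b\}$ can be solved, for a given matrix $\AAA$, when $\Psi$ is accessed through its proximal map. The known rates in function values and feasibility violation are $O(\norm{\AAA}/N)$ in the convex case and $O(\norm{\AAA}^2/N^2)$ in the strongly convex case, and they are optimal for the worst matrix. We show that the norm can be replaced by the $N$-th entropy number of $\AAA$, an explicit function of its singular values. This is achieved by one Lagrangian-based method, ELAG, which needs no information on the singular values or on the modulus of strong convexity. We then prove a lower bound for each fixed matrix with a large enough null space, which matches up to absolute constants. For example, a bound on the Frobenius norm gives the dimension-free rates $O(N^{-3/2})$ and $O(N^{-3})$. The same results determine the first-order complexity of smooth convex minimization under an arbitrary matrix bound on the Hessian.
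\end{abstract}

\section{Introduction}\label{Sec:Intro}
Lagrangian-based methods are the standard tool for convex problems whose difficulty lies in a linear coupling constraint $\AAA x=b$. They originate in the method of multipliers \cite{H1969,P1969} and its proximal analysis \cite{R1976}. In their linearized forms, an iteration asks only for a proximal step on the objective and for products with $\AAA$ and $\AAA^T$.

\medskip
Their rates of convergence have been studied at length. Smoothing \cite{N2005} and primal-dual steps \cite{CP2011} give the order $1/N$, which Li and Lin \cite{LL2019} obtained in non-ergodic form for linearized ADMM. Sabach and Teboulle \cite{ST2022} unified this theory. Their scheme FLAG turns any nice primal algorithmic map into a method whose function values and feasibility violation decay like $1/N$, and like $1/N^2$ under strong convexity. For recent developments see \cite{HHXF2026,ZSPY2026}. When proximal steps are used and the parameters are well chosen, the bounds are proportional to $\norm{\AAA}/N$ and $\norm{\AAA}^2/N^2$. Linear rates are known under further regularity of the problem at its solution; see, e.g., \cite{DLY2026}.

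\medskip
The lower bounds of Ouyang and Xu \cite{OX2021} and of Woodworth and Srebro \cite{WS2016} show that these orders cannot be improved in general. However, they use particular matrices, with about $N$ singular values comparable to the largest one. The matrices of inverse problems and of data analysis often have decaying singular values instead. The conjugate gradient method profits from such decay when the objective is quadratic \cite{AL1986}, and cutting-plane methods converge linearly when there are only a few constraints \cite{NY1983,X2022}. Between these special cases lies the basic question: {\em given the matrix $\AAA$, what is the fastest rate that a method can guarantee for all convex objectives?}

\medskip
We answer this question up to absolute constants. Let $s_1\ge\dots\ge s_m$ be the singular values of $\AAA$, let $\sigma\ge0$ be the modulus of strong convexity, and let $D$ and $c/2$ bound the norms of a solution and of a multiplier. Put
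\begin{equation}\label{eq:main}
e_N(\AAA):=\max_{1\le j\le m}\big(2^{-N}s_1s_2\cdots s_j\big)^{1/j},
\qquad
\RRR_N:=\min\left\{\frac{cD\,e_N(\AAA)}{N},\ \frac{c^2\,e_N(\AAA)^2}{\sigma N^2}\right\}.
\end{equation}
We construct a method that reaches the error $8\RRR_N$ with $O(N)$ proximal steps and matrix-vector products (Theorem \ref{T:Primal}). We also prove that, for every $\AAA$ whose null space has dimension at least $2N+2$, no deterministic method can guarantee an error below $\RRR_{3N}/1000$ with $N$ proximal steps (Theorem \ref{T:Lower}). One always has $e_N(\AAA)\le\norm{\AAA}$, and the difference is often large. If $s_i$ is of order $i^{-a}$, the optimal rates are $N^{-1-a}$ and $N^{-2-2a}$. These are results on oracle complexity: the method stores its past steps, and in each iteration it solves auxiliary convex programs whose size depends on $N$ but not on the dimensions of $\AAA$.

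\medskip
Several earlier works are close in aim. Spectrum-dependent gradient complexities were obtained in \cite{LZXYF2023} for quadratics and for functions with a Lipschitz Hessian. Curvature is learned online in the accelerated quasi-Newton method of \cite{JM2023}, whose gain depends on the dimension. A model of the matrix is learned in \cite{KOS2025} to save matrix-vector products in bilinear games. There the strategy sets are explicit, whereas here every access to the objective is counted. The method of \cite{RN2023} unites the subgradient and ellipsoid methods for nonsmooth problems. Finally, \cite{MBGM2026} couples a descent step with a rule for selecting points in nested convex sets, and solves up to logarithms a problem of Guzm\'an \cite{G2015} on smooth minimization over $\ell_p$ balls. A coupling of this kind is also at work below.

Our method takes its extrapolation step from Lan's accelerated level method \cite{L2015}. Its centering rule is a regularized form of the method of inscribed ellipsoids of Tarasov, Khachiyan and Erlikh \cite{TKE1988}, and the regularizer is the one used in confidence-weighted learning \cite{CDP2008}. The lower bound starts from the bisection argument of Nemirovski and Yudin \cite{NY1983}. The new elements are a single potential under which the cutting-plane cost and the acceleration cost add instead of multiplying, and a device that makes the bisection argument resist proximal queries of arbitrary step size.

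\medskip
Section \ref{Sec:Form} states the model. Section \ref{Sec:ELAG} presents the method, called ELAG for Ellipsoidal LAGrangian method, and Section \ref{Sec:Analysis} analyzes it. The lower bound is proved in Section \ref{Sec:Lower}. Section \ref{Sec:Appl} applies the results to typical spectra, to block models and to smooth minimization.

\section{Problem Formulation}\label{Sec:Form}
We study the model
\[
\mbox{(P)}\qquad \min\{\Psi(x):\ \AAA x=b,\ x\in\rr^n\},
\]
where $\Psi:\rr^n\to(-\infty,+\infty]$ is proper, lower semi-continuous and $\sigma$-strongly convex with $\sigma\ge0$, and $\AAA$ is a nonzero $m\times n$ matrix. Its Lagrangian is $\Lag(x,y)=\Psi(x)+\act{y,\AAA x-b}$.

\begin{assumption}\label{A:Saddle}
The Lagrangian has a saddle point $(x^*,y^*)$ with $\norm{x^*}\le D$ and $2\norm{y^*}\le c$.
\end{assumption}

Here $c,D>0$, and $D=\infty$ is allowed when $\sigma>0$. In \eqref{eq:main}, the first term of the minimum is omitted if $D=\infty$ and the second if $\sigma=0$. We write $\CCC(\AAA,\sigma,D,c)$ for the class of all such problems with the matrix $\AAA$. As in the analysis of \cite{ST2022}, accuracy is measured by
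\[
\Err(x):=\Psi(x)-\Psi(x^*)+c\norm{\AAA x-b}.
\]
The saddle point property gives $\Psi(x)-\Psi(x^*)\ge-(c/2)\norm{\AAA x-b}$. Hence
\begin{equation}\label{eq:err}
\Err(x)\le\eps\quad\Longrightarrow\quad |\Psi(x)-\Psi(x^*)|\le\eps\quad\mbox{and}\quad\norm{\AAA x-b}\le 2\eps/c.
\end{equation}

\begin{definition}[Proximal oracle]\label{D:Oracle}
A query is a pair $(v,\tau)$ with $v\in\rr^n$, $\tau\ge0$ and $\sigma+\tau>0$. The oracle returns the point
\[
x=\argmin_{\xi}\Big\{\Psi(\xi)-\act{v,\xi}+\frac{\tau}{2}\norm{\xi}^2\Big\}
\]
and the value $\Psi(x)$.
\end{definition}

This covers proximal steps of any length at any point, and, when $\sigma>0$, the minimization of $\Lag(\cdot,y)$.

\medskip
The singular values $s_1\ge\dots\ge s_m\ge0$ are the square roots of the eigenvalues of $\AAA\AAA^T$. Up to an absolute factor, $e_N(\AAA)$ is the smallest radius for which $2^N$ balls cover the image of the unit ball under $\AAA$ \cite{GKS1987}. This explains the name entropy number, but we shall use only formula \eqref{eq:main}. Let $\log_2^+u=\max\{\log_2u,0\}$. Since $\prod_i\max\{1,s_i/t\}=\max_{0\le j\le m}s_1\cdots s_j/t^j$, we have for every $t>0$
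\begin{equation}\label{eq:entropy}
t\ge e_N(\AAA)\quad\Longleftrightarrow\quad\sum_{i=1}^m\log_2^+(s_i/t)\le N,
\end{equation}
and the sum equals $N$ when $t=e_N(\AAA)$. Since $e_N(\AAA)$ is nonincreasing in $N$,
\begin{equation}\label{eq:scaling}
\RRR_{jN}\le\RRR_N/j\qquad\mbox{for all integers } j,N\ge1.
\end{equation}

We close with some notation. For $G\succeq0$ we put $\norm{u}_G=\act{u,Gu}^{1/2}$, and $\log$ is the natural logarithm. For $\Sigma\succ0$, the ellipsoid $E(\zeta,\Sigma)$ is the set $\{\zeta+\Sigma^{1/2}u:\norm{u}\le1\}$. It lies in the half-space $\{\act{a,\cdot}\le\beta\}$ if and only if $\act{a,\zeta}+\norm{a}_\Sigma\le\beta$.

\section{An Ellipsoidal Framework for Lagrangian-based Methods}\label{Sec:ELAG}
The method works on the multipliers. We describe it for the problem
\begin{equation}\label{eq:dual}
\min_{y\in\rr^m}\ F(y):=\varphi(y)+h(y),
\end{equation}
where $h$ is a known proper, lower semi-continuous and convex function, and $\varphi$ has the following property.

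\begin{definition}[Matrix smoothness]
Let $H\succeq0$. A differentiable convex function $\varphi:\rr^m\to\rr$ is {\em $H$-smooth} if $\varphi(y+d)\le\varphi(y)+\act{\nabla\varphi(y),d}+\frac12\norm{d}_H^2$ for all $y,d\in\rr^m$.
\end{definition}

An {\em evaluation} is the computation of $\varphi$ and $\nabla\varphi$ at one point. The matrix $H$ is not known to the method. For problem (P) we shall take $h=0$ and
\begin{equation}\label{eq:phi}
\varphi(y)=-\min_x\Big\{\Lag(x,y)+\frac{\tau}{2}\norm{x}^2\Big\}.
\end{equation}
The conjugate of a $\mu$-strongly convex function has a $(1/\mu)$-Lipschitz gradient. Hence this $\varphi$ is $H$-smooth with $H=\AAA\AAA^T/(\sigma+\tau)$. One evaluation costs the oracle call $(-\AAA^Ty,\tau)$ and one product with each of $\AAA^T$ and $\AAA$.

\medskip
The basic operation is a multiplier step in a metric $G\succ0$. The metric is kept from one step to the next, and is enlarged whenever it proves too small.

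\medskip\noindent
{\bf The procedure $\Step(y)$.} Evaluate $\varphi$ at $y$. Then compute
\begin{equation}\label{eq:step}
y^+=\argmin_z\Big\{h(z)+\act{\nabla\varphi(y),z-y}+\frac12\norm{z-y}_G^2\Big\},\qquad d=y^+-y,
\end{equation}
evaluate $\varphi$ at $y^+$, and test whether
\begin{equation}\label{eq:descent}
\varphi(y^+)\le\varphi(y)+\act{\nabla\varphi(y),d}+\frac12\norm{d}_G^2.
\end{equation}
If the test fails, put $q=\nabla\varphi(y^+)-\nabla\varphi(y)$, replace $G$ by $G+qq^T/\act{q,d}$, and go back to \eqref{eq:step}. If it holds, return $y^+$, the number $a=\norm{d}_G$, and the affine function
\[
\ell(z)=\varphi(y)+\act{\nabla\varphi(y),d}+h(y^+)-\act{Gd,z-y^+}.
\]

The function $\ell$ is the sum of the linearization of $\varphi$ at $y$ and of the linearization of $h$ at $y^+$ with the subgradient $-\nabla\varphi(y)-Gd$. Together with \eqref{eq:descent}, this gives the three properties that we need:
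\begin{equation}\label{eq:cut}
\ell\le F,\qquad \norm{\nabla\ell}_{G^{-1}}=a,\qquad F(y^+)\le\ell(y)-\frac{a^2}{2}.
\end{equation}

It remains to choose the points $y$. Fix parameters $\delta,\rho>0$. Suppose that $k$ steps have returned $(\ell_i,a_i)$, $i\le k$, and that $U_k$ is the smallest value of $F$ at the returned points. We consider the polyhedron
\[
P_k=\big\{(z,l)\in\rr^m\times\rr:\ l\le U_k,\ \ \ell_i(z)-\delta a_i\le l\ \ \mbox{for } i=1,\dots,k\big\}.
\]
For an ellipsoid $E(\zeta,\Sigma)\subset P_k$, write $\zeta=(z,l)$, let $\Sigma_z$ be the leading $m\times m$ block of $\Sigma$, and let $\Sigma_l$ be its last diagonal entry. The inclusion implies $0<\sqrt{\Sigma_l}\le U_k-l$. The {\em potential} of the ellipsoid is
\begin{equation}\label{eq:potential}
\Phi_k(\zeta,\Sigma)=\frac{\norm{z}^2+\tr\Sigma_z}{2\rho^2}-\frac m2-\frac12\log\frac{\det\Sigma}{\rho^{2m}\delta^4}+\psi(U_k-l),
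\qquad \psi(\Delta):=\frac{\delta^2}{\Delta}-\log\frac{\Delta}{\delta^2}.
\end{equation}
The function $\psi$ is convex and decreasing on $(0,\infty)$. We denote by $W_k$ the infimum of $\Phi_k$ over all ellipsoids contained in $P_k$.

\begin{center}
\fbox{\parbox{0.95\textwidth}{{\bf ELAG -- Ellipsoidal LAGrangian method}
\begin{enumerate}
\item[1.] {\bf Input:} An accuracy $\eps>0$ and a radius $c>0$. For $K=1,2,4,\dots$, perform the run described in items 2 and 3, and abandon it once it has used $300K$ evaluations.
\item[2.] {\bf Initialization:} Set $\lambda=\eps K^2/c^2$, $\delta^2=\eps K$, $\rho^2=c^2/K$ and $G=\lambda I$. Compute $(\bar y^1,a_1,\ell_1)=\Step(0)$ and put $U_1=F(\bar y^1)$.
\item[3.] {\bf Iterations:} For $k=1,2,\dots$
\begin{enumerate}
\item[3.1.] Stop the method if
\begin{equation}\label{eq:stop}
\min_{\norm{y}\le c}\ \max_{i\le k}\ \ell_i(y)\ \ge\ U_k-\eps.
\end{equation}
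\item[3.2.] Find $E(\zeta^k,\Sigma^k)\subset P_k$, with $\zeta^k=(z^k,l_k)$, such that $\Phi_k(\zeta^k,\Sigma^k)\le W_k+1/60$.
\item[3.3.] Put $\Delta_k=U_k-l_k$ and $\alpha_k=\Delta_k/(\Delta_k+\delta^2)$, and compute
\[
y^k=(1-\alpha_k)\bar y^k+\alpha_kz^k,\qquad (y^+,a_{k+1},\ell_{k+1})=\Step(y^k).
\]
Let $\bar y^{k+1}$ be the better of $\bar y^k$ and $y^+$, and put $U_{k+1}=F(\bar y^{k+1})$.
\end{enumerate}
\end{enumerate}}}
\end{center}

\begin{remark}[Comments on ELAG]
\begin{itemize}
\item[(i)] The first three terms of \eqref{eq:potential} favor large ellipsoids, but only up to the width $\rho$ in each direction of the multiplier space. Directions that no cut has touched therefore cost nothing, which is why the dimension does not enter the rate. The last term records the progress of the upper bound $U_k$.
\item[(ii)] In the variables $(\zeta,\Sigma^{1/2})$, item 3.2 is a convex problem with a log-determinant objective and second-order cone constraints, and it has to be solved only to a constant accuracy. Its constraints involve only the subspace $V\times\rr$, where $V$ is spanned by $\nabla\ell_1,\dots,\nabla\ell_k$. By Fischer's determinant inequality, we may take $z\in V$ and $\Sigma$ block diagonal, equal to $\rho^2I$ on $V^\perp$. Thus item 3.2 involves matrices of order at most $k+1$. The test \eqref{eq:stop} also reduces to $V$.
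\item[(iii)] The parameters satisfy $\delta^2=\lambda\rho^2$. We use this identity repeatedly.
\end{itemize}
\end{remark}

\section{Convergence Analysis of ELAG}\label{Sec:Analysis}
We first show that the metric is enlarged only $O(K)$ times, that $W_k$ stays in an interval of length $O(K)$, and that $W_k$ increases by a constant in every iteration. The rates follow in Section \ref{SSec:Rates}.

\subsection{The Key Lemmas}
In this subsection $\varphi$ is $H$-smooth. We consider one run, without the limit on its evaluations, whose parameter $K$ satisfies
\begin{equation}\label{eq:hyp}
\eps\ge\frac{4c^2\,e_K(H^{1/2})^2}{K^2},\qquad\mbox{that is,}\qquad \frac{\sqrt\lambda}{2}\ge e_K(H^{1/2}).
\end{equation}

\begin{lemma}[The metric]\label{L:Metric}
The test \eqref{eq:descent} fails at most $8K$ times during the run, and at all times $\log\det(G/\lambda)\le3.2K$.
\end{lemma}
\begin{proof}
Let $\bar H$ be obtained from $H$ by replacing each eigenvalue $\mu$ by $\max\{4\mu,\lambda\}$. Then $\bar H\succeq\lambda I$ and $\bar H\succeq4H$. By \eqref{eq:hyp} and \eqref{eq:entropy}, $\det(\bar H/\lambda)\le4^K$.

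Consider a failed test. By convexity,
\[
\act{q,d}\ge\varphi(y^+)-\varphi(y)-\act{\nabla\varphi(y),d}>\tfrac12\norm{d}_G^2 ,
\]
so the update is well defined. It adds $ww^T$ to $G$, where $w=q/\act{q,d}^{1/2}$. The Cauchy--Schwarz inequality gives $\norm{w}_{G^{-1}}^2\ge\act{w,d}^2/\norm{d}_G^2>1/2$. Hence $\det G$ is multiplied by at least $3/2$. On the other hand, $\varphi$ is $(\bar H/4)$-smooth. The co-coercivity of its gradient \cite[Theorem 2.1.5]{N2018} gives $\act{q,d}\ge4\norm{q}_{\bar H^{-1}}^2$, that is, $\norm{w}_{\bar H^{-1}}^2\le1/4$.

After $J$ failures we have $G\preceq\bar H+\sum_{j\le J}w_jw_j^T$. Adding $w_jw_j^T$ to a matrix $M\succeq\bar H$ multiplies its determinant by $1+\norm{w_j}_{M^{-1}}^2\le5/4$. Therefore
\[
(3/2)^J\le\det(G/\lambda)\le4^K(5/4)^J .
\]
It follows that $J\le K\log4/\log(6/5)\le8K$, and then $\det(G/\lambda)\le(4\cdot(5/4)^8)^K\le e^{3.2K}$.
\end{proof}

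\begin{lemma}[The range of the potential]\label{L:Range}
We have $W_1\ge-7.7K$. If the test \eqref{eq:stop} fails at iteration $k$, then $W_k\le5.6K$.
\end{lemma}
\begin{proof}
Let $E(\zeta,\Sigma)\subset P_1$, and put $\Delta=U_1-l$ and $u=\norm{z}^2/\rho^2$. We have $\det\Sigma\le\Sigma_l\det\Sigma_z\le\Delta^2\det\Sigma_z$, and $\tr X-m-\log\det X\ge0$ for $X=\Sigma_z/\rho^2$. Hence
\[
\Phi_1(\zeta,\Sigma)\ge u/2-2\log(\Delta/\delta^2).
\]
Let $G$ be the metric at the end of the first step, which was taken at $y=0$. By \eqref{eq:cut}, $\ell_1(z)\ge U_1+a_1^2/2-a_1\norm{z}_G$. Since $l\ge\ell_1(z)-\delta a_1$, we obtain
\[
\Delta\le a_1(\norm{z}_G+\delta)-a_1^2/2\le(\norm{z}_G+\delta)^2/2\le\norm{z}_G^2+\delta^2 .
\]
All eigenvalues of $G/\lambda$ are at least $1$, so Lemma \ref{L:Metric} gives $G\preceq\lambda e^{3.2K}I$. Thus $\Delta/\delta^2\le e^{3.2K}(1+u)$, and
\[
\Phi_1(\zeta,\Sigma)\ge u/2-2\log(1+u)-6.4K\ge-1.3-6.4K\ge-7.7K .
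\]

Now suppose that \eqref{eq:stop} fails. Then some $z$ with $\norm{z}\le c$ satisfies $\ell_i(z)\le U_k-\eps$ for all $i\le k$. With the current metric $G$, take
\[
\zeta=(z,\,U_k-\eps/2),\qquad\Sigma=\operatorname{diag}\big(\delta^2G^{-1},\,\eps^2/4\big).
\]
This ellipsoid lies in $\{l\le U_k\}$. The metric only increases, so $\norm{\nabla\ell_i}_{G^{-1}}\le a_i$ for all $i\le k$. Hence
\[
\ell_i(z)-\delta a_i-(U_k-\eps/2)+\big(\delta^2\norm{\nabla\ell_i}_{G^{-1}}^2+\eps^2/4\big)^{1/2}\le0,
\]
and the ellipsoid lies in $P_k$. Since $\delta^2G^{-1}=\rho^2\lambda G^{-1}\preceq\rho^2I$ and $\delta^2=\eps K$, we find
\[
W_k\le\frac K2+\frac12\log\det(G/\lambda)+\log(2K)+\big(2K+\log(2K)\big)\le4.1K+2\log(2K)\le5.6K. \qedhere
\]
\end{proof}

The next lemma adapts the argument of \cite{TKE1988} to the potential \eqref{eq:potential}.

\begin{lemma}[Nearly optimal ellipsoids overlap]\label{L:Overlap}
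Let $E(\zeta,\Sigma)$ and $E(\zeta',\Sigma')$ be contained in $P_k$, and suppose that
\[
\Phi_k(\zeta,\Sigma)+\Phi_k(\zeta',\Sigma')<2W_k+\log(9/8).
\]
Then each of the two ellipsoids contains the center of the other.
\end{lemma}
\begin{proof}
By symmetry, it suffices to prove that $\zeta\in E(\zeta',\Sigma')$. Write $\Sigma=BB^T$ and $\Sigma'=BS^2B^T$ with $S\succ0$. Put $\zeta'-\zeta=Bw$ and $\bar\zeta=(\zeta+\zeta')/2$, and define
\[
\Sigma_1=B\Big(\frac{I+S}{2}\Big)^2B^T,\qquad\Sigma_2=B\Big(S+\frac14ww^T\Big)B^T .
\]
We claim that $E(\bar\zeta,\Sigma_1)$ and $E(\bar\zeta,\Sigma_2)$ lie in $P_k$. Let $\act{a,\cdot}\le\beta$ be one of the constraints of $P_k$, with slacks $r$ at $\zeta$ and $r'$ at $\zeta'$. Then $\norm{B^Ta}\le r$ and $\norm{SB^Ta}\le r'$, and the slack at $\bar\zeta$ is $(r+r')/2$. The triangle inequality gives $\norm{a}_{\Sigma_1}\le(r+r')/2$. Moreover,
\[
\norm{a}_{\Sigma_2}^2=\act{B^Ta,SB^Ta}+\tfrac14(r-r')^2\le rr'+\tfrac14(r-r')^2=\tfrac14(r+r')^2 .
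\]
This proves the claim.

Since $S\preceq((I+S)/2)^2\preceq(I+S^2)/2$, we have for $j=1,2$
\[
\bar\zeta\bar\zeta^T+\Sigma_j\preceq\tfrac12\big(\zeta\zeta^T+\Sigma\big)+\tfrac12\big(\zeta'\zeta'^T+\Sigma'\big).
\]
The first term of \eqref{eq:potential} is a monotone linear function of $\zeta\zeta^T+\Sigma$, and the last term is convex in $\zeta$. So each of these terms, evaluated at $(\bar\zeta,\Sigma_j)$, is at most the average of its values at the two given ellipsoids. Using $W_k\le\Phi_k(\bar\zeta,\Sigma_j)$ and the hypothesis, we get
\[
\frac{\det\Sigma_j}{(\det\Sigma\,\det\Sigma')^{1/2}}<\frac98,\qquad j=1,2 .
\]
For $j=1$ the left side equals $\prod_i(1+\mu_i)^2/(4\mu_i)$, where the $\mu_i$ are the eigenvalues of $S$. Every factor is at least $1$, and is at least $9/8$ if $\mu_i\le1/2$. Hence $S\succ I/2$. For $j=2$ the left side equals $1+\act{w,S^{-1}w}/4$, so $\act{w,S^{-1}w}<1/2$. Consequently,
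\[
\norm{\zeta-\zeta'}_{(\Sigma')^{-1}}^2=\act{w,S^{-2}w}\le2\act{w,S^{-1}w}<1. \qedhere
\]
\end{proof}

We come to the main step. A new cut either removes the current center or yields an accelerated decrease of $U_k$, and the potential detects both events.

\begin{lemma}[Progress]\label{L:Progress}
If the test \eqref{eq:stop} fails at iteration $k$, then $W_{k+1}\ge W_k+1/10$.
\end{lemma}
\begin{proof}
We have $P_{k+1}\subset P_k$ and $U_{k+1}\le U_k$. Take any $E(\zeta',\Sigma')\subset P_{k+1}$, with $\zeta'=(z',l')$. Then
\begin{equation}\label{eq:shift}
\Phi_{k+1}(\zeta',\Sigma')-\Phi_k(\zeta',\Sigma')=\psi(U_{k+1}-l')-\psi(U_k-l')\ge0 .
\end{equation}
We must show that $\Phi_{k+1}(\zeta',\Sigma')\ge W_k+1/10$, so we may assume that $\Phi_k(\zeta',\Sigma')<W_k+1/10$. Since $1/10+1/60<\log(9/8)$, Lemma \ref{L:Overlap} applies to this ellipsoid and to $E(\zeta^k,\Sigma^k)$. It has two consequences.

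First, $\zeta^k\in P_{k+1}$, so $\ell_{k+1}(z^k)\le l_k+\delta a_{k+1}$. Also $\ell_{k+1}(\bar y^k)\le F(\bar y^k)=U_k$. From \eqref{eq:cut} and the definition of $y^k$ we obtain
\begin{align*}
U_{k+1}&\le\ell_{k+1}(y^k)-\frac{a_{k+1}^2}{2}\le(1-\alpha_k)U_k+\alpha_k(l_k+\delta a_{k+1})-\frac{a_{k+1}^2}{2}\\
&\le U_k-\alpha_k\Delta_k+\frac{\alpha_k^2\delta^2}{2}\le U_k-\frac{\alpha_k\Delta_k}{2},
\end{align*}
where the last inequality uses $\alpha_k\delta^2\le\Delta_k$.

Second, $\zeta'\in E(\zeta^k,\Sigma^k)$, so $|l'-l_k|\le(\Sigma^k_l)^{1/2}\le\Delta_k$. Thus $U_k-l'\le2\Delta_k$. Since $\psi$ is convex and $-\psi'(\Delta)=(\delta^2+\Delta)/\Delta^2$, the difference in \eqref{eq:shift} is at least
\[
-\psi'(2\Delta_k)\,(U_k-U_{k+1})\ge\frac{\delta^2+2\Delta_k}{4\Delta_k^2}\cdot\frac{\Delta_k^2}{2(\Delta_k+\delta^2)}\ge\frac18 .
\]
As $\Phi_k(\zeta',\Sigma')\ge W_k$, the proof is complete.
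\end{proof}

\subsection{Rate of Convergence}\label{SSec:Rates}
\begin{theorem}[Rate for the multiplier problem]\label{T:Dual}
Let $\varphi$ be $H$-smooth, and let $N\ge1$ be an integer such that
\[
\eps\ge\frac{4c^2\,e_N(H^{1/2})^2}{N^2}.
\]
Then ELAG stops after at most $1200N$ evaluations. At termination, $F(\bar y^k)\le F(y)+\eps$ for all $y$ with $\norm{y}\le c$.
\end{theorem}
\begin{proof}
Every run is well defined. Indeed, each $\Step$ ends, since $\det G$ grows geometrically at failed tests while the argument of Lemma \ref{L:Metric} bounds their number for any $\lambda>0$. The argument of Lemma \ref{L:Range} then shows that $W_k$ is finite whenever item 3.2 is reached.

Let $K<2N$ be the first power of two with $K\ge N$. It satisfies \eqref{eq:hyp}. If \eqref{eq:stop} fails at iterations $1,\dots,k$ of this run, then Lemmas \ref{L:Range} and \ref{L:Progress} give $(k-1)/10\le13.3K$. So the run stops after at most $133K+2\le135K$ calls of $\Step$. Each call uses two evaluations, plus one for every failed test \eqref{eq:descent}. By Lemma \ref{L:Metric}, the total is at most $278K$, and the run is not abandoned. All runs together use at most $300(1+2+\dots+K)<1200N$ evaluations. The last assertion follows from \eqref{eq:stop} and $\ell_i\le F$.
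\end{proof}

To solve (P) with accuracy $\eps$, we put $\tau=\eps/D^2$ (so $\tau=0$ if $D=\infty$) and $\Psi_\tau=\Psi+(\tau/2)\norm{\cdot}^2$. We apply ELAG, with accuracy $\eps/2$ and radius $c$, to the function \eqref{eq:phi}. Each cut then has the form
\begin{equation}\label{eq:primalcut}
\ell_i(y)=-\Psi_\tau(x^i)-\act{y,\AAA x^i-b},
\end{equation}
where $x^i$ is an answer of the oracle. At termination we return $\hat x=\sum_i\theta_ix^i$, where the weights $\theta$ minimize
\begin{equation}\label{eq:master}
\sum_{i\le k}\theta_i\Psi_\tau(x^i)+c\,\Big\Vert\sum_{i\le k}\theta_i(\AAA x^i-b)\Big\Vert
\end{equation}
over the unit simplex. Like the sequence of FLAG, the output is a convex combination of the results of the primal steps. The only inputs are $\eps$, $c$ and $D$.

\begin{theorem}[Function values and feasibility violation rates]\label{T:Primal}
Let (P) belong to $\CCC(\AAA,\sigma,D,c)$, and let $N\ge1$ be an integer such that $\eps\ge8\RRR_N$. Then the method stops after at most $1200N$ calls of the proximal oracle, and as many products with each of $\AAA$ and $\AAA^T$. Its output satisfies $\Err(\hat x)\le\eps$. In particular,
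\[
|\Psi(\hat x)-\Psi(x^*)|\le\eps\qquad\mbox{and}\qquad\norm{\AAA\hat x-b}\le2\eps/c .
\]
\end{theorem}
\begin{proof}
Here $e_N(H^{1/2})^2=e_N(\AAA)^2/(\sigma+\tau)$. So Theorem \ref{T:Dual} applies with accuracy $\eps/2$ as soon as
\[
\eps(\sigma+\tau)\ge8c^2e_N(\AAA)^2/N^2 .
\]
This holds if $\eps\ge8c^2e_N(\AAA)^2/(\sigma N^2)$. Since $\eps\tau=\eps^2/D^2$, it also holds if $\eps\ge8cD\,e_N(\AAA)/N$. This proves the bound on the number of calls.

By \eqref{eq:primalcut} and the minimax theorem, the minimal value of \eqref{eq:master} equals $-\min_{\norm{y}\le c}\max_i\ell_i(y)$. By \eqref{eq:stop}, it is at most $-U_k+\eps/2$. Taking $x=x^*$ in \eqref{eq:phi} gives $-U_k\le\Psi_\tau(x^*)\le\Psi(x^*)+\eps/2$. Since $\Psi$ is convex and $\Psi\le\Psi_\tau$, we conclude that $\Psi(\hat x)+c\norm{\AAA\hat x-b}\le\Psi(x^*)+\eps$. The last assertion is \eqref{eq:err}.
\end{proof}

\section{A Matching Lower Bound for Every Matrix}\label{Sec:Lower}
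We now consider an arbitrary deterministic method. It knows $\AAA$, $b$, $\sigma$, $D$ and $c$, makes $N$ adaptive queries $(v^j,\tau_j)$ to the proximal oracle, and returns a point $\hat x$. All its other computations are free. We shall build $\Psi$ from one new affine piece per query.

\subsection{Two Resisting Oracles}
The first lemma is a version of the bisection argument of \cite{NY1983}.

\begin{lemma}[Bisection]\label{L:Bisect}
Let $\gamma,\eta,r_1,\dots,r_k>0$ satisfy $\gamma r_i\ge2\eta$ for all $i$, and
\begin{equation}\label{eq:budget}
\sum_{i=1}^k\Big(1+\Big\lfloor\log_8\frac{\gamma r_i}{2\eta}\Big\rfloor\Big)>N .
\end{equation}
There is a rule which, in each round $j=1,\dots,N$, announces a $\gamma$-Lipschitz function $f_j:\rr^k\to\rr$, receives a point $p^j$, and replies with an affine function $\ell_j$, in such a way that:
\begin{itemize}
\item[(i)] $\ell_j(p^j)=f_j(p^j)$ and $\norm{\nabla\ell_j}\le\gamma$;
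\item[(ii)] $f_j\ge\eta$, and $f_j\ge\ell_{j'}$ for all $j'\ge j$, everywhere on $\rr^k$;
\item[(iii)] there is a point $p^*$ with $|p_i^*|\le r_i$ for all $i$ and $\ell_j(p^*)\le0$ for all $j$.
\end{itemize}
\end{lemma}
\begin{proof}
For each coordinate, the rule keeps an interval $[z_i-d_i,z_i+d_i]$ and a slope $g_i$. Initially $z_i=0$, $d_i=r_i$ and $g_i=\gamma$. It announces
\[
f_j(p)=\max_{i}\ g_i\big(|p_i-z_i|+d_i/2\big).
\]
Given $p^j$, it picks an index $i$ attaining the maximum at $p^j$, and a sign $\varsigma\in\{-1,1\}$ with $\varsigma(p_i^j-z_i)\ge0$. It replies with $\ell_j(p)=g_i(\varsigma(p_i-z_i)+d_i/2)$. It then replaces $(z_i,d_i,g_i)$ by $(z_i-3\varsigma d_i/4,\ d_i/4,\ g_i/2)$.

Item (i) and the inequality $\ell_j\le f_j$ are clear. The new interval is contained in the old one, and $\ell_j(p)\le0$ when $p_i$ lies in the new interval. So (iii) holds for the final vector of centers. Next, $f_{j+1}\le f_j$, because the updated term is at most
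\[
\frac{g_i}{2}\Big(|p_i-z_i|+\frac{3d_i}{4}+\frac{d_i}{8}\Big)\le g_i\Big(|p_i-z_i|+\frac{d_i}{2}\Big).
\]
Finally, an update divides $g_id_i/2$ by $8$. The $i$-th term of \eqref{eq:budget} is the number of updates needed to bring $g_id_i/2$ below $\eta$. Hence some coordinate still has $g_id_i/2\ge\eta$ after $N$ rounds, and (ii) follows.
\end{proof}

A proximal step can travel arbitrarily far, so this rule cannot be applied to the query point itself. We use the null space of $\AAA$ to penalize all future pieces in proportion to the length of the step.

Suppose that $s_k>0$, and identify $\rr^k$ with the span of the first $k$ right singular vectors of $\AAA$. Points of the subspace $\rr^k\times\ker\AAA$ of $\rr^n$ are written $x=(u,w)$. Given orthonormal vectors $\nu_1,\nu_2,\dots$ in $\ker\AAA$ and affine functions $\ell_1,\ell_2,\dots$ on $\rr^k$, we put
\[
\beta=2\gamma,\qquad u_j=\nabla\ell_j,\qquad w_j=2\beta(\nu_1+\dots+\nu_{j-1})+\beta\nu_j,\qquad x_j=(u_j,w_j),
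\]
and
\begin{equation}\label{eq:hard}
\Psi_j(x)=\frac\sigma2\norm{x}^2+\min\Big\{-\sum_{i\le j}\theta_i\ell_i(0):\ \theta\ge0,\ \sum_{i\le j}\theta_i=1,\ \sum_{i\le j}\theta_ix_i=x\Big\}.
\end{equation}
The value is $+\infty$ if no such $\theta$ exists. This function is proper, lower semi-continuous and $\sigma$-strongly convex.

Consider a query $(v,\tau)$ to $\Psi_j$, and put $t=\sigma+\tau>0$. Answering it amounts to minimizing a convex quadratic function of $\theta$ over the simplex. For $x=\sum_i\theta_ix_i$, let $(p,q)$ be the orthogonal projection of $v-tx$ onto $\rr^k\times\ker\AAA$. We call it the {\em landing point}. The partial derivative with respect to $\theta_i$ is the negative of the {\em score}
\[
\ell_i(p)+\act{w_i,q}.
\]
Thus $\theta$ is optimal if and only if it is supported on indices of maximal score.

\begin{lemma}[Resisting a proximal query]\label{L:Resist}
Suppose that $j-1$ rounds of the rule of Lemma \ref{L:Bisect} have been played, and that $\nu_1,\dots,\nu_j$ are fixed. For every query $(v,\tau)$ there is a point $p^j$ with the following property. If $\ell_j$ is the reply to $p^j$, then the optimal weights $\theta$ and the landing point $(p,q)$ of the query for $\Psi_j$ satisfy
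\begin{equation}\label{eq:resist}
f_j(p)\le\ell_j(p)+t\beta^2\theta_j .
\end{equation}
\end{lemma}
\begin{proof}
For $L\in\rr$, consider the trial problem in which $\ell_j$ is the constant function $L$, so that $x_j$ is replaced by $(0,w_j)$. Its answer is unique and lies in a fixed polytope. Its objective is jointly continuous in the weights and in $L$. Hence the answer, and with it the landing point $(p(L),q(L))$, is a bounded continuous function of $L$. By the intermediate value theorem, there is an $L$ with $L=f_j(p(L))$. Let $\theta^\circ$, $x^\circ$ and $(p^\circ,q^\circ)$ be optimal weights, the answer and the landing point of this trial problem. We take $p^j=p^\circ$.

By Lemma \ref{L:Bisect}(i), $\ell_j(p^\circ)=L$. So the scores of the trial problem are $\ell_i(p^\circ)+\act{w_i,q^\circ}$ for all $i\le j$, including $i=j$. Let $x$ be the answer for $\Psi_j$, and put $d=x-x^\circ$. Then $(p,q)-(p^\circ,q^\circ)=-td$, so the $i$-th score of the actual problem minus that of the trial problem equals $-t\act{x_i,d}$. Each of $\theta$ and $\theta^\circ$ maximizes the weighted sum of its own scores. Adding the two resulting inequalities gives $\sum_i(\theta_i-\theta_i^\circ)\act{x_i,d}\le0$. Since $\sum_i(\theta_i-\theta_i^\circ)x_i=d-\theta_j^\circ(u_j,0)$, we get
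\[
\norm{d}^2\le\theta_j^\circ\act{(u_j,0),d},\qquad\mbox{and therefore}\qquad\norm{d}\le\gamma\theta_j^\circ .
\]
Now $\act{d,\nu_j}=\beta(\theta_j-\theta_j^\circ)$ and $\beta=2\gamma$. It follows that $|\theta_j-\theta_j^\circ|\le\theta_j^\circ/2$, and so $\theta_j^\circ\le2\theta_j$. The function $f_j-\ell_j$ is $2\gamma$-Lipschitz and vanishes at $p^\circ$. Hence
\[
f_j(p)-\ell_j(p)\le2\gamma t\norm{d}\le4t\gamma^2\theta_j=t\beta^2\theta_j. \qedhere
\]
\end{proof}

\subsection{The Optimal Rate}
\begin{theorem}[Lower bound]\label{T:Lower}
Let $N\ge1$, and let $\AAA$ be any nonzero matrix with $\dim\ker\AAA\ge2N+2$. For every deterministic method that makes $N$ queries, there is a problem in $\CCC(\AAA,\sigma,D,c)$, with $b=0$, on which
\[
\Err(\hat x)\ge\RRR_{3N}/1000 .
\]
Moreover, if $\sigma>0$ and one of the queries has the form $(-\AAA^Ty,0)$, then on the same problem $\min_x\Lag(x,y)\le\Psi(x^*)-\RRR_{3N}/1000$.
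\end{theorem}
\begin{proof}
{\em Parameters.} Put $\bar s=e_{3N}(\AAA)>0$, and let $k$ be the smaller of $N+1$ and the number of indices with $s_i\ge\bar s$. Define
\[
D'=\min\Big\{D,\frac{c\bar s}{32\sigma(N+1)}\Big\},\quad\gamma=\frac{D'}{4\sqrt{N+1}},\quad r_i=\frac{cs_i}{2\sqrt{N+1}},\quad\eta=\frac{c\bar sD'}{16(N+1)},
\]
with $D'=D$ if $\sigma=0$. Then $\sigma D'^2\le\eta/2$, and $\gamma r_i/(2\eta)=s_i/\bar s\ge1$ for $i\le k$. Condition \eqref{eq:budget} is obvious if $k=N+1$. Otherwise it holds because $\sum_{i\le k}\log_8(s_i/\bar s)=N$, by the equality case of \eqref{eq:entropy}. Since $N+1\le2N$, we also have
\begin{equation}\label{eq:eta}
\frac\eta4=\min\Big\{\frac{cD\bar s}{64(N+1)},\frac{c^2\bar s^2}{2048\,\sigma(N+1)^2}\Big\}\ge\frac{\RRR_{3N}}{1000}.
\end{equation}

{\em Construction.} On receiving the query $(v^j,\tau_j)$, choose a unit vector $\nu_j\in\ker\AAA$ orthogonal to $v^1,\dots,v^j$ and to $\nu_1,\dots,\nu_{j-1}$. Choose $\ell_j$ by Lemma \ref{L:Resist}, and answer according to $\Psi_j$. After the method has returned $\hat x$, choose a unit vector $\nu_{N+1}\in\ker\AAA$ orthogonal to $\hat x$, to all $v^j$ and to $\nu_1,\dots,\nu_N$. These are at most $2N+1$ linear conditions, so all the choices are possible. Let $\ell_{N+1}$ be a constant $\omega\in[\eta/2,\eta]$, and put $\Psi=\Psi_{N+1}$.

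{\em Consistency.} Consider the $j$-th query, with its weights $\theta$, answer $x$ and landing point $(p,q)$, and put $t=\sigma+\tau_j$. We have $\act{q,\nu_j}=-t\beta\theta_j$. For $i>j$ we have $\act{q,\nu_i}=0$, since $\nu_i$ is orthogonal to $v^j$ and to $x$. Also $\ell_i\le f_j$ for $j<i\le N+1$, by Lemma \ref{L:Bisect}(ii). For these $i$, the $i$-th score minus the $j$-th score is therefore
\[
\ell_i(p)-\ell_j(p)+\beta\act{\nu_j,q}\le f_j(p)-\ell_j(p)-t\beta^2\theta_j\le0,
\]
by \eqref{eq:resist}. So $\theta$, extended by zeros, remains optimal for $\Psi$. Hence all the points and values given to the method are the true answers for $\Psi$, for every $\omega\in[\eta/2,\eta]$.

{\em The saddle point.} Put $x^*=x_{N+1}=(0,w_{N+1})$. Then $\AAA x^*=0$ and $\norm{x^*}^2=\beta^2(4N+1)\le D'^2$. In particular, $\sigma\norm{x^*}^2\le\omega$. Let $p^*$ be given by Lemma \ref{L:Bisect}(iii). Let $y^*$ have the coordinates $-p_i^*/s_i$, $i\le k$, along the first $k$ left singular vectors, and no other components. Then $\act{y^*,\AAA x}=-\act{p^*,u}$ for $x=(u,w)$, and $\norm{y^*}\le c/2$ because $k\le N+1$.

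Take $x$ in the domain of $\Psi$, with weights $\theta$ attaining the minimum in \eqref{eq:hard}. Since $\act{x_i,x^*}\ge0$ for all $i$, we have $\norm{x}\ge\theta_{N+1}\norm{x^*}$. Thus
\begin{equation}\label{eq:saddle}
\Lag(x,y^*)=\frac\sigma2\norm{x}^2-\sum_{i\le N+1}\theta_i\ell_i(p^*)\ge\frac\sigma2\,\theta_{N+1}^2\norm{x^*}^2-\theta_{N+1}\,\omega .
\end{equation}
The right side is nonincreasing in $\theta_{N+1}\in[0,1]$. At $\theta_{N+1}=1$ it equals $\frac\sigma2\norm{x^*}^2-\omega=\Psi(x^*)$. So $(x^*,y^*)$ is a saddle point, the problem belongs to $\CCC(\AAA,\sigma,D,c)$, and $\Psi(x^*)\le-\omega/2$.

{\em The error.} Take $\omega=\eta/2$. If $\Psi(\hat x)=+\infty$, the first assertion is trivial. Otherwise $\hat x$ has the weight $\theta_{N+1}=0$, since it is orthogonal to $\nu_{N+1}$. By \eqref{eq:saddle}, $\Psi(\hat x)+c\norm{\AAA\hat x}\ge\Lag(\hat x,y^*)\ge0$. Hence $\Err(\hat x)\ge\eta/4$.

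Finally, for a query $(-\AAA^Ty,0)$, the value $\min_x\Lag(x,y)$ is determined by the answer, so it is the same for $\omega=\eta/2$ and for $\omega=\eta$. Weak duality for $\omega=\eta$ bounds it by $\frac\sigma2\norm{x^*}^2-\eta$. This number is $\eta/2$ below the optimal value for $\omega=\eta/2$. Both assertions now follow from \eqref{eq:eta}.
\end{proof}

Some condition on the null space is necessary: if $\AAA$ is injective, then the constraint alone determines $x^*$. The condition can always be met by appending zero columns to $\AAA$, which leaves $e_N(\AAA)$ unchanged.

\medskip
The two bounds combine into a formula for the complexity. Put $\kappa=\min\{cD/\eps,\ c/\sqrt{\sigma\eps}\}$ and
\begin{equation}\label{eq:NN}
\NNN(\eps):=\min\Big\{N\ge1:\ \sum_{i=1}^m\log_2^+\frac{\kappa s_i}{N}\le N\Big\}.
\end{equation}
The classical bounds correspond to $\kappa\norm{\AAA}$ iterations.

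\begin{corollary}[The complexity of model (P)]\label{C:Complexity}
On $\CCC(\AAA,\sigma,D,c)$, ELAG finds $\hat x$ with $\Err(\hat x)\le\eps$ using at most $9600\,\NNN(\eps)$ oracle calls. If $\dim\ker\AAA\ge\NNN(\eps)$, then every deterministic method that does so with at most $N\ge1$ calls has $N\ge\NNN(\eps)/3000$.
\end{corollary}
\begin{proof}
By \eqref{eq:entropy}, $\NNN(\eps)$ is the smallest $N$ with $\RRR_N\le\eps$. By \eqref{eq:scaling}, $8\RRR_{8\NNN(\eps)}\le\eps$, and Theorem \ref{T:Primal} gives the upper bound. Suppose that a method succeeds with $N<\NNN(\eps)/3000$ calls. Then $\dim\ker\AAA\ge2N+2$. Theorem \ref{T:Lower} and \eqref{eq:scaling} give $\eps\ge\RRR_{3N}/1000\ge\RRR_{3000N}$, which contradicts the minimality of $\NNN(\eps)$.
\end{proof}

\begin{remark}
Up to rounding and a factor of two, $\NNN(\eps)$ equals
\[
\min_{t>0}\Big\{\sum_{i}\log_2^+(s_i/t)+\kappa t\Big\}.
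\]
The first term is the cost of a cutting-plane method in the directions with $s_i>t$. The second is the cost of an accelerated method for a matrix of norm $t$. Running one of these methods inside the other would multiply the two costs, while ELAG pays their sum for the best threshold $t$.
\end{remark}

\section{Applications: Spectra, Block Models and Smooth Problems}\label{Sec:Appl}
\subsection{Example I: Typical Spectra}
The statements on optimality below assume the condition of Theorem \ref{T:Lower} on the null space.
\begin{itemize}
\item {\em Flat spectrum.} Taking $j=N$ in \eqref{eq:main} gives $e_N(\AAA)\ge s_N/2$ for $N\le m$. So if $s_{3N}$ is comparable to $\norm{\AAA}$, then the orders $\norm{\AAA}/N$ and $\norm{\AAA}^2/N^2$ are optimal for this very matrix.
\item {\em Bounded Frobenius norm.} From $\log_2^+u\le u^2/2$ and \eqref{eq:entropy} we get
\begin{equation}\label{eq:frob}
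e_N(\AAA)\le\norm{\AAA}_F/\sqrt{2N}.
\end{equation}
ELAG therefore has the rates $O(cD\norm{\AAA}_F/N^{3/2})$ and $O(c^2\norm{\AAA}_F^2/(\sigma N^3))$.
\item {\em Polynomial decay.} Let $s_i\le Ci^{-a}$ with $a>0$. Since $j!\ge(j/e)^j$, we have
\[
e_N(\AAA)\le Ce^aN^{-a}\max_{u>0}u^a2^{-u}.
\]
The rates are $O(N^{-1-a})$ and $O(N^{-2-2a})$. They are optimal when $s_i$ is of exact order $i^{-a}$ and $m\ge3N$.
\item {\em Low rank.} If $\AAA$ has rank $r$, then $e_N(\AAA)\le2^{-N/r}\norm{\AAA}$. We recover the linear convergence of cutting-plane methods, without knowing $r$.
\end{itemize}

\subsection{Example II: The Block Model}
Consider
\[
\min_{u,v}\{f(u)+g(v):\ Au+Bv=b\},
\]
where $f$ and $g$ are proper, lower semi-continuous and convex, and $g$ is $\sigma$-strongly convex with $\sigma\ge0$. Assume that there is a saddle point with $\norm{v^*}\le D$ and $2\norm{y^*}\le c$. As in linearized ADMM, suppose that the augmented Lagrangian can be minimized exactly in the block $u$. Here this is needed with a penalty matrix $G^{-1}$, which is a multiple of the identity minus a matrix of low rank. This setting includes inequality constraints and the linear composite model, for which $A=\pm I$.

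With $\tau=\eps/D^2$ and $g_\tau=g+(\tau/2)\norm{\cdot}^2$, we take
\[
\varphi(y)=-\min_v\{g_\tau(v)+\act{y,Bv}\},\qquad h(y)=-\inf_u\{f(u)+\act{y,Au-b}\}.
\]
Then \eqref{eq:step} becomes the alternating minimization step of Tseng \cite{T1991} in the metric $G$:
\begin{align*}
v^+&=\argmin_v\{g_\tau(v)+\act{y,Bv}\},\\
u^+&\in\argmin_u\Big\{f(u)+\act{y,Au}+\frac12\norm{Au+Bv^+-b}_{G^{-1}}^2\Big\},\\
y^+&=y+G^{-1}(Au^++Bv^+-b).
\end{align*}
Indeed, $\nabla\varphi(y)=-Bv^+$. The optimality of $u^+$ means that $-A^Ty^+\in\partial f(u^+)$, so $b-Au^+\in\partial h(y^+)$. These two facts give the optimality condition of \eqref{eq:step}.

\begin{corollary}[Block model]
The conclusion of Theorem \ref{T:Primal} holds for the block model with $e_N(B)$ in place of $e_N(\AAA)$. The method solves at most $1200N$ subproblems in each block.
\end{corollary}
\begin{proof}
The function $\varphi$ is $H$-smooth with $H=BB^T/(\sigma+\tau)$. The cut returned by $\Step$ is $\ell(z)=-f(u^+)-g_\tau(v^+)-\act{z,Au^++Bv^+-b}$, which has the form \eqref{eq:primalcut}. The proof of Theorem \ref{T:Primal} now applies without change.
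\end{proof}

\subsection{Example III: Smooth Convex Minimization}
Theorems \ref{T:Dual} and \ref{T:Lower} also settle a question in which there are no constraints.

\begin{corollary}[Complexity under a matrix bound on the Hessian]\label{C:Smooth}
Let $H\succeq0$ be a nonzero $m\times m$ matrix. Define $\NNN(\eps)$ by \eqref{eq:NN}, with $\kappa=c/\sqrt\eps$ and with the eigenvalues of $H^{1/2}$ as the $s_i$. Consider the $H$-smooth convex functions that have a minimizer of norm at most $c/2$. Without knowing $H$, ELAG finds a point with function value gap at most $\eps$ in at most $2400\,\NNN(\eps)$ evaluations. Every deterministic method needs at least $\NNN(\eps)/3000$ evaluations in the worst case, counting one at the returned point, even if it knows $H$.
\end{corollary}
\begin{proof}
The upper bound is Theorem \ref{T:Dual} with $h=0$ and $N=2\NNN(\eps)$. For a method that makes $N$ evaluations, take $\AAA=(H^{1/2},0)$ with $2N+2$ zero columns, $\sigma=1$ and $D=\infty$. For each problem in $\CCC(\AAA,1,\infty,c)$, the function $\varphi(y)=-\min_x\Lag(x,y)$ is $H$-smooth and is minimized at $y^*$. An evaluation at $y$ is obtained from the query $(-\AAA^Ty,0)$. By the second assertion of Theorem \ref{T:Lower}, there is such a function with gap at least $\RRR_{3N}/1000$ at all $N$ evaluated points. We conclude as in Corollary \ref{C:Complexity}.
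\end{proof}

In particular, by \eqref{eq:frob} and Theorem \ref{T:Dual}, ELAG reaches the accuracy
\[
\frac{2c^2\tr H}{N^3}
\]
in $O(N)$ evaluations, while the bound for the fast gradient method \cite{N2018} is of order $c^2\norm{H}/N^2$. For example, the average logistic loss over data vectors of norm at most one has $\tr H\le1/4$, whatever the dimension and the number of samples. If $F$ is moreover $\mu$-strongly convex and $c$ bounds the distance to its minimizer, then the accuracy $\eps=\mu c^2/8$ halves this bound. Restarting from the returned point thus gives linear convergence, with $O(1+(\tr H/\mu)^{1/3})$ evaluations for each halving.

\section{Conclusion}
For a given constraint matrix, the rate at which model (P) can be solved by proximal steps is governed by the entropy numbers of the matrix. The classical rates $1/N$ and $1/N^2$ correspond to a flat spectrum, and the linear rates of cutting-plane methods correspond to low rank. ELAG is optimal up to absolute constants in these two cases and in all intermediate ones, without being told which case it faces. We have not optimized the constants. It remains open whether the lower bound extends to randomized methods, and whether the same rates can be attained with iterations as cheap as those of F\-LAG.

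\begin{thebibliography}{99}
\bibitem{AL1986} O. Axelsson and G. Lindskog. On the rate of convergence of the preconditioned conjugate gradient method. {\em Numer. Math.}, 48:499--523, 1986.
\bibitem{CP2011} A. Chambolle and T. Pock. A first-order primal-dual algorithm for convex problems with applications to imaging. {\em J. Math. Imaging Vision}, 40:120--145, 2011.
\bibitem{CDP2008} K. Crammer, M. Dredze, and F. Pereira. Exact convex confidence-weighted learning. In {\em Advances in Neural Information Processing Systems 21}, 2008.
\bibitem{DLY2026} L. Ding, H. Lu, and J. Yang. On the local linear convergence of operator splitting methods for conic programming. arXiv:2608.16054, 2026.
\bibitem{GKS1987} Y. Gordon, H. K\"onig, and C. Sch\"utt. Geometric and probabilistic estimates for entropy and approximation numbers of operators. {\em J. Approx. Theory}, 49:219--239, 1987.
\bibitem{G2015} C. Guzm\'an. Open problem: The oracle complexity of smooth convex optimization in nonstandard settings. In {\em Conference on Learning Theory}, 2015.
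\bibitem{HHXF2026} X. He, N.-J. Huang, Y.-B. Xiao, and Y.-P. Fang. Convergence of iterates and improved rates for accelerated augmented Lagrangian methods for linearly constrained convex optimization. arXiv:2605.19467, 2026.
\bibitem{H1969} M. R. Hestenes. Multiplier and gradient methods. {\em J. Optim. Theory Appl.}, 4:303--320, 1969.
\bibitem{JM2023} R. Jiang and A. Mokhtari. Accelerated quasi-Newton proximal extragradient: Faster rate for smooth convex optimization. In {\em Advances in Neural Information Processing Systems 36}, 2023.
\bibitem{KOS2025} I. Karmarkar, L. O'Carroll, and A. Sidford. Solving zero-sum games with fewer matrix-vector products. In {\em IEEE Symposium on Foundations of Computer Science}, 2025.
\bibitem{L2015} G. Lan. Bundle-level type methods uniformly optimal for smooth and nonsmooth convex optimization. {\em Math. Program.}, 149:1--45, 2015.
\bibitem{LL2019} H. Li and Z. Lin. Accelerated alternating direction method of multipliers: An optimal $O(1/K)$ nonergodic analysis. {\em J. Sci. Comput.}, 79:671--699, 2019.
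\bibitem{LZXYF2023} Y. Liu, H. Zhao, Y. Xu, P. Yue, and C. Fang. Accelerated gradient algorithms with adaptive subspace search for instance-faster optimization. arXiv:2312.03218, 2023.
\bibitem{MBGM2026} D. Mart\'inez-Rubio, B. Bullins, C. Guzm\'an, and M. Molina. Near-optimal acceleration for smooth $\ell_p/\ell_q$ nondual convex first-order oracle optimization. Preprint, 2026.
\bibitem{NY1983} A. S. Nemirovski and D. B. Yudin. {\em Problem Complexity and Method Efficiency in Optimization}. Wiley, 1983.
\bibitem{N2005} Yu. Nesterov. Smooth minimization of non-smooth functions. {\em Math. Program.}, 103:127--152, 2005.
\bibitem{N2018} Yu. Nesterov. {\em Lectures on Convex Optimization}. Springer, second edition, 2018.
\bibitem{OX2021} Y. Ouyang and Y. Xu. Lower complexity bounds of first-order methods for convex-concave bilinear saddle-point problems. {\em Math. Program.}, 185:1--35, 2021.
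\bibitem{P1969} M. J. D. Powell. A method for nonlinear constraints in minimization problems. In R. Fletcher, editor, {\em Optimization}, pages 283--298. Academic Press, 1969.
\bibitem{R1976} R. T. Rockafellar. Augmented Lagrangians and applications of the proximal point algorithm in convex programming. {\em Math. Oper. Res.}, 1:97--116, 1976.
\bibitem{RN2023} A. Rodomanov and Yu. Nesterov. Subgradient ellipsoid method for nonsmooth convex problems. {\em Math. Program.}, 199:305--341, 2023.
\bibitem{ST2022} S. Sabach and M. Teboulle. Faster Lagrangian-based methods in convex optimization. {\em SIAM J. Optim.}, 32:204--227, 2022.
\bibitem{TKE1988} S. P. Tarasov, L. G. Khachiyan, and I. I. Erlikh. The method of inscribed ellipsoids. {\em Soviet Math. Dokl.}, 37:226--230, 1988.
\bibitem{T1991} P. Tseng. Applications of a splitting algorithm to decomposition in convex programming and variational inequalities. {\em SIAM J. Control Optim.}, 29:119--138, 1991.
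\bibitem{WS2016} B. Woodworth and N. Srebro. Tight complexity bounds for optimizing composite objectives. In {\em Advances in Neural Information Processing Systems 29}, 2016.
\bibitem{X2022} Y. Xu. First-order methods for problems with $O(1)$ functional constraints can have almost the same convergence rate as for unconstrained problems. {\em SIAM J. Optim.}, 32:1759--1790, 2022.
\bibitem{ZSPY2026} B. Zhang, H. Song, X. Pang, and Y. Yang. A Lagrangian framework with faster ergodic and nonergodic convergence rates for convex optimization. arXiv:2612.04964, 2026.
\end{thebibliography}

\end{document}
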